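\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\M}{\mathfrak M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Orb}{\mathcal O}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Dis}{Dis}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SO}{SO}
\newcommand{\proofpart}[2]{\par\medskip\noindent\fbox{Part #1: #2}\par\nobreak\smallskip}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}{Corollary}
\renewcommand{\thecorintro}{\Alph{corintro}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{Question}{Question}
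\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Moduli spaces of RCD(0,N)-structures]{Moduli spaces of RCD(0,N)-structures on simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $N=14$ and for every integer $N\geq20$, we construct a closed simply connected $N$-manifold whose moduli space of $\RCD(0,N)$-structures has non-trivial rational homotopy groups in every degree $d\geq2$, with exponentially growing ranks. The same holds for its moduli space of smooth metrics of positive Ricci curvature. First, we show that fine continuous Gromov--Hausdorff approximations between $\RCD(0,N)$-structures on a closed orientable $N$-manifold are homotopy equivalences. From this we obtain a continuous analogue of the Albanese map in each cohomological degree, which detects families of metrics produced by gauge transformations. Allowing infinite fundamental groups, we also find moduli spaces of $\RCD(0,N)$-structures whose homotopy groups are infinite in every positive degree, and others that are disconnected.
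\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed manifold that carries one metric with a given curvature bound usually carries many, and their moduli space records how they deform into one another. For positive Ricci curvature, Kreck and Stolz \cite{KS} found moduli spaces with infinitely many path components. Higher homotopy groups are harder to reach, and Hanke, Schick and Steimle \cite{HSS} posed the problem of constructing non-zero classes in them. There has since been progress for the space of metrics itself \cite{BEW}, and for the observer moduli space, where one divides only by the diffeomorphisms fixing a tangent frame \cite{BWW}. For the quotient by the full diffeomorphism group, Tuschmann and Wiemeler \cite{TW} found higher rational homotopy classes in the case of non-negative Ricci curvature, on products with a torus. (After a correction in 2026, their result concerns tori of dimension at least $5$; see the account in \cite{FJ}.) The Ricci-flat metrics on a K3 surface give a simply connected example with non-trivial rational cohomology \cite{GKT,Degen}. None of these tori, products or K3 surfaces admits positive Ricci curvature.

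Mondino and Navarro \cite{MN} extended the subject to $\RCD(0,N)$ spaces, the metric measure spaces with non-negative Ricci curvature and dimension at most $N$ in the synthetic sense. They proved a counterpart of the theorem of Tuschmann and Wiemeler, and Navarro \cite{Navarro} showed that all the moduli spaces are contractible when $N=2$. The non-trivial classes in \cite{MN} come from a flat factor, and so require an infinite fundamental group. This leaves the following question.

\begin{Question}
Can the moduli space of $\RCD(0,N)$-structures on a simply connected compact space have non-trivial homotopy groups? In which degrees can such groups occur?
\end{Question}

We show that they can occur in all degrees $d\geq2$ at once. Section \ref{sec:moduli} fixes the terminology, Section \ref{sec:albanese} recalls the Albanese map and describes our substitute for it, and Section \ref{sec:results} states the results.

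\subsection{Moduli spaces of $\RCD(K,N)$-structures}\label{sec:moduli}

Let $K\in\R$ and $N\in[1,\infty)$. An $\RCD(K,N)$ space is an infinitesimally Hilbertian metric measure space satisfying the Lott--Sturm--Villani condition $\mathrm{CD}(K,N)$. The next definition follows \cite{MN}.

\begin{Definition}
An \emph{$\RCD(K,N)$-structure} on a compact topological space $X$ is an $\RCD(K,N)$ space $Z=(X,\mathrm d,\mathfrak m)$ whose distance induces the given topology and whose measure has full support. The \emph{moduli space} $\M_{K,N}(X)$ is the set of these structures up to measure-preserving isometry. It carries the measured Gromov--Hausdorff (mGH) topology, which is metrizable.
\end{Definition}

A map $f\colon Z'\to Z$ between metric spaces is an \emph{$\epsilon$-approximation} if its image is $\epsilon$-dense and its distortion
\[
\Dis(f):=\sup_{a,b\in Z'}|\mathrm d(f(a),f(b))-\mathrm d'(a,b)|
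\]
is at most $\epsilon$. If $Z_n\to Z$ in the mGH topology, then there are $\epsilon_n$-approximations $Z_n\to Z$ with $\epsilon_n\to0$.

For a closed smooth $N$-manifold $X$, we write $\mathcal M_{\Ric>0}(X)$ and $\mathcal M_{\Ric\geq0}(X)$ for the corresponding spaces of Riemannian metrics, with the $C^\infty$ topology, divided by the full diffeomorphism group. Passing to the distance and the volume measure gives, for $K\leq0$, continuous maps
\begin{equation}\label{eq:smooth}
\mathcal M_{\Ric>0}(X)\longrightarrow\mathcal M_{\Ric\geq0}(X)\longrightarrow\M_{K,N}(X).
\end{equation}

\subsection{The Albanese map and its higher analogues}\label{sec:albanese}

The universal cover of a compact $\RCD(0,N)$ space splits as $S\times\R^k$, where the \emph{soul} $S$ is a compact $\RCD(0,N-k)$ space and $k$ is the order of growth of the fundamental group. Deck transformations respect the splitting. They act on $S$ through a homomorphism $\rho$, and on $\R^k$ through a crystallographic group, with finite kernel \cite[Section 2.2]{MN}. The \emph{Albanese map} sends the structure to the resulting flat orbifold.

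There are three main theorems in \cite{MN}. Convergence of structures lifts to equivariant convergence of universal covers (Theorem A there). The Albanese map and the soul depend continuously on the structure (Theorem B). The homotopy groups of moduli spaces of flat metrics therefore appear in those of $\M_{0,N}$ (Theorem C). If $X$ is simply connected, however, then $k=0$ and the Albanese map is constant.

A flat metric on a torus amounts to an inner product on $H^1$. As in the theory of intermediate Jacobians, we replace $H^1$ by $H^j$.

\begin{Notation}
For a closed manifold $X$, we denote:
\begin{itemize}
\item[(i)] by $\Lambda(X)$ the group of graded ring automorphisms of $H^*(X;\Z)$;
\item[(ii)] by $\mathcal Q^j(X)$ the convex cone of inner products on $H^j(X;\R)$.
\end{itemize}
The group $\Lambda(X)$ acts on $\mathcal Q^j(X)$ by $(\theta\cdot q)(\theta\alpha,\theta\beta)=q(\alpha,\beta)$.
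\end{Notation}

For smooth metrics, harmonic forms define a continuous map to $\mathcal Q^j(X)/\Lambda(X)$. In the mGH topology it is not even clear how to compare the cohomology of nearby structures, because topology can disappear under non-collapsed convergence. We will see that it does not disappear when the limit is homeomorphic to the terms of the sequence.

\subsection{Main results}\label{sec:results}

Theorem A of \cite{MN} rests on the fact that approximations preserve the fundamental group. For manifolds of dimension $N$, we extend this fact to the whole homotopy type.

\begin{thmintro}\label{thmA}
Let $K\in\R$, and let $X$ be a closed connected orientable topological manifold of dimension $N\geq2$. Let $Z$ and $Z_n$ be $\RCD(K,N)$-structures on $X$, and let $f_n\colon Z_n\to Z$ be continuous $\epsilon_n$-approximations, with $\epsilon_n\to0$. Then, for large $n$, the map $f_n$ has degree $\pm1$ and induces an automorphism of $H^*(X;\Z)$. If $K\geq0$, it is a homotopy equivalence.
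\end{thmintro}

Such maps $f_n$ exist whenever $Z_n\to Z$ (Lemma \ref{lem:approx}). Degree computations near a regular point go back to Cheeger and Colding \cite{CC}, and related ones underlie the results on limits of orientations in \cite{MaPo,MoPe}. The use of a Hopfian property to pass from surjectivity to bijectivity is borrowed from \cite{MN}.

The second result provides the higher analogues of the Albanese map.

\begin{thmintro}\label{thmB}
Let $K$, $N$ and $X$ be as in Theorem \ref{thmA}, and let $j\geq0$. One can assign to every $\RCD(K,N)$-structure $Z$ on $X$ an inner product $q_Z\in\mathcal Q^j(X)$ in such a way that:
\begin{itemize}
\item[(i)] $q_{Z'}=\phi^*\cdot q_Z$ for every isomorphism $\phi\colon Z'\to Z$;
\item[(ii)] if $Z_n\to Z$ in the mGH topology and $f_n\colon Z_n\to Z$ are continuous $\epsilon_n$-approximations with $\epsilon_n\to0$, then $(f_n^*)^{-1}\cdot q_{Z_n}\to q_Z$.
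\end{itemize}
In particular, $[Z]\mapsto[q_Z]$ is a continuous map $\mathcal J^j\colon\M_{K,N}(X)\to\mathcal Q^j(X)/\Lambda(X)$.
\end{thmintro}

The assignment involves choices, but the homotopy class of $\mathcal J^j$ does not, because $\mathcal Q^j(X)$ is convex.

We now come to the main theorem. Let $M$ be the blow-up of $\CP^3$ along a line and a point outside that line. Let $\Orb:=\mathbb T^3/\{\pm1\}$, where $\mathbb T^3=\R^3/\Z^3$.

\begin{thmintro}\label{thmC}
Let $F$ be a point, or a closed $5$-connected manifold of positive Ricci curvature. Consider the simply connected manifold
\[
X=M\times F\times\Sph^3\times\Sph^5,
\]
of dimension $N=14+\dim F$. For every $K\leq0$, there are continuous maps
\[
\Orb\xrightarrow{\ \Sigma\ }\mathcal M_{\Ric>0}(X)\longrightarrow\M_{K,N}(X)\xrightarrow{\ \Phi\ }\Orb
\]
whose composition is a rational homotopy equivalence. Consequently, with base point in the image of $\Sigma$,
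\begin{equation}\label{eq:rank}
\dim_\Q\big(\pi_d(\M_{K,N}(X))\otimes\Q\big)\geq\frac{3^{d-1}}{2d}\qquad\text{for every }d\geq2.
\end{equation}
\end{thmintro}

Taking for $F$ a point or a sphere of dimension at least $6$, and using \eqref{eq:smooth}, we obtain the following corollary.

\begin{corintro}\label{corA}
For $N=14$ and for every integer $N\geq20$, there is a closed simply connected $N$-manifold $X$ such that each of $\M_{0,N}(X)$, $\mathcal M_{\Ric\geq0}(X)$ and $\mathcal M_{\Ric>0}(X)$ has non-trivial rational homotopy groups in every degree $d\geq2$, of dimension at least $3^{d-1}/(2d)$.
\end{corintro}

To our knowledge, these are the first simply connected spaces whose moduli space of $\RCD(0,N)$-structures is shown to be non-contractible. We also know of no earlier non-zero class in a higher homotopy group of the full moduli space $\mathcal M_{\Ric>0}$, as sought in \cite{HSS}. The strategy of retracting onto a finite-dimensional model is that of \cite{TW,MN}, and the metrics we use are connection metrics with small fibres, as in \cite{Poor,Nash}.

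The last two results concern infinite fundamental groups. The first keeps the hypotheses on $X$ and $N$ of \cite[Theorem C]{MN}, but changes the flat factor so as to reach every positive degree.

\begin{thmintro}\label{thmD}
There is a closed flat $18$-manifold $Y$ with the following property. Let $N\in[1,\infty)$, and let $X$ be a compact simply connected space admitting an $\RCD(0,N)$-structure. Then the symmetric square $\Sym^2(\mathbb T^3)$ is a homotopy retract of $\M_{0,N+18}(X\times Y)$. In particular, the fundamental group of this moduli space contains $\Z^3$, and its higher homotopy groups satisfy the bound \eqref{eq:rank}.
\end{thmintro}

In degree zero, the index-theoretic invariants of \cite{KS} are not available for $\RCD$ spaces. We use the action of the fundamental group on the soul instead. Let $H$ be the Hantzsche--Wendt manifold, that is, the closed flat $3$-manifold with finite first homology.

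\begin{thmintro}\label{thmE}
For every integer $N\geq5$, the moduli space $\M_{0,N}(\Sph^2\times H\times\mathbb T^{N-5})$ is disconnected.
\end{thmintro}

\begin{Remark}
In Theorems \ref{thmA}, \ref{thmB}, \ref{thmC} and \ref{thmE}, the parameter $N$ equals the dimension of the manifold, and the proofs use this. We do not know whether these results hold for larger $N$, where collapsed structures are allowed.
\end{Remark}

Section \ref{sec:prelim} collects the tools, and Section \ref{sec:proofs} contains the proofs. Numbered references to \cite{MN} are to its arXiv version.

\section{Preliminaries}\label{sec:prelim}

Sections \ref{sec:approx} and \ref{sec:reif} contain the metric input for Theorems \ref{thmA} and \ref{thmB}. Sections \ref{sec:orb} and \ref{sec:fano} study the spaces $\Orb$ and $M$ of Theorem \ref{thmC}.

\subsection{Continuous approximations}\label{sec:approx}

\begin{Lemma}\label{lem:approx}
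Let $Z$ be a metric space homeomorphic to a closed manifold, and let $\epsilon>0$. There is $\delta>0$ such that, for every compact metric space $Z'$:
\begin{itemize}
\item[(i)] two continuous maps $Z'\to Z$ at uniform distance less than $\delta$ are homotopic;
\item[(ii)] every $\delta$-approximation $Z'\to Z$ is uniformly $\epsilon$-close to a continuous map;
\item[(iii)] if $f,f'\colon Z'\to Z$ are $\delta$-approximations, then $f'$ is uniformly $\epsilon$-close to $g\circ f$ for some isometry $g$ of $Z$.
\end{itemize}
\end{Lemma}

\begin{proof}
Embed $Z$ topologically in a Euclidean space, and fix a retraction $r$ of a neighbourhood onto $Z$. Applying $r$ to the straight-line homotopy gives (i).

For (ii), let $f$ be a $\delta$-approximation, and let $\{\chi_i\}$ be a partition of unity subordinate to a finite cover of $Z'$ by balls $B_\delta(z_i)$. If $\chi_i(z)\neq0$, then $\mathrm d(f(z_i),f(z))\leq2\delta$. By uniform continuity of the embedding and of $r$ near $Z$, the map $z\mapsto r(\sum_i\chi_i(z)f(z_i))$ is defined and $\epsilon$-close to $f$ once $\delta$ is small.

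For (iii), consider $\delta_n$-approximations $f_n,f_n'\colon Z_n'\to Z$ with $\delta_n\to0$. Choose $h_n\colon Z\to Z_n'$ with $\mathrm d(f_nh_n(z),z)\leq\delta_n$ for all $z$. Then $\Dis(f_n'h_n)\leq4\delta_n$. By the Arzel\`a--Ascoli argument, a subsequence of $f_n'h_n$ converges uniformly to a distance-preserving map $g\colon Z\to Z$, which is onto because $Z$ is compact. Since $h_nf_n$ moves points by at most $2\delta_n$, the uniform distance between $f_n'$ and $gf_n$ tends to $0$ along this subsequence. This proves (iii) by contradiction.
\end{proof}

\subsection{Non-collapsed structures}\label{sec:reif}

We need two known results. Both concern an integer $N\geq2$.

\begin{Theorem}[\cite{DG,Honda,BGHZ}; see also {\cite[Section 2]{ZZ}}]\label{th:nc}
If an $\RCD(K,N)$ space has topological dimension $N$, then its measure is a constant multiple of $\mathcal H^N$, and at almost every point its tangent cone is $\R^N$.
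\end{Theorem}

\begin{Theorem}[Reifenberg theorem, \cite{CC,KM,BNS}]\label{th:reif}
For every $\eta>0$ there is $\delta=\delta(\eta,N)>0$ with the following property. Let $(Z,\mathrm d,\mathcal H^N)$ be an $\RCD(-\delta,N)$ space. Suppose that the ball $B_{1/\delta}(z)$ is $\delta$-close, in the pointed Gromov--Hausdorff sense, to the ball of the same radius in $\R^N$. Then there is a continuous injective map $u\colon B_4(z)\to\R^N$ with $u(z)=0$ and $\Dis(u)\leq\eta$.
\end{Theorem}

\begin{Remark}\label{rem:chart}
Suppose that $Z$ is a topological $N$-manifold and that $\eta<1$. Then $u$ is an open embedding, by invariance of domain. Points at distance $3$ from $z$ are sent outside $B_2(0)$, so $u(B_3(z))\cap B_2(0)$ is both open and closed in $B_2(0)$. Hence the image of $u$ contains $B_2(0)$.
\end{Remark}

\subsection{The orbifold $\Orb$}\label{sec:orb}

We write $\Orb=\R^3/G$, where $G:=\Z^3\rtimes\{\pm1\}$ acts on $\R^3$ by the maps $t\mapsto\pm t+m$.

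\begin{Lemma}\label{lem:orb}
The space $\Orb$ is simply connected, and $\dim_\Q(\pi_d(\Orb)\otimes\Q)\geq3^{d-1}/(2d)$ for every $d\geq2$. An integer matrix with non-zero determinant induces a rational homotopy equivalence $\Orb\to\Orb$.
\end{Lemma}

\begin{proof}
The group $G$ is generated by point reflections. These have fixed points, so the finite complex $\Orb$ is simply connected \cite{Armstrong}. Its rational cohomology is the invariant part of $H^*(\mathbb T^3;\Q)$, namely $\Q$ in degree $0$ and $\bigwedge^2\Q^3$ in degree $2$. A non-singular integer matrix acts invertibly on it, and the last assertion follows from the Whitehead--Serre theorem.

By the Hurewicz theorem, there is a map $\Sph^2\vee\Sph^2\vee\Sph^2\to\Orb$ inducing an isomorphism on rational homology, and hence on rational homotopy groups. By Hilton's theorem \cite{Hilton}, $\pi_{k+1}(\Sph^2\vee\Sph^2\vee\Sph^2)$ has one summand $\pi_{k+1}(\Sph^{k+1})=\Z$ for each basic product of weight $k$ in three letters. Witt's formula gives the number of these products:
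\[
\frac1k\sum_{i\mid k}\mu(k/i)\,3^{i}\ \geq\ \frac1k\Big(3^k-\sum_{1\leq i\leq k/2}3^i\Big)\ \geq\ \frac{3^k}{2k}.
\]
Take $k=d-1$.
\end{proof}

\subsection{A Fano threefold with a rigid cubic form}\label{sec:fano}

\begin{Proposition}\label{prop:fano}
The manifold $M$ is simply connected and admits a metric of positive Ricci curvature. Its integral cohomology is torsion-free and concentrated in even degrees, with $H^2(M;\Z)\cong\Z^3$. The only automorphisms of $H^2(M;\Z)$ that preserve the cubic form $C(\xi):=\langle\xi^3,[M]\rangle$ up to sign are $\pm\mathrm{id}$.
\end{Proposition}

\begin{proof}
The fundamental group and the additive cohomology are given by the usual blow-up formulas. Let $h$ be the hyperplane class, and let $e$ and $e'$ be the classes of the exceptional divisors over the point and over the line. The projections from the line and from the point, together with the blow-down, embed $M$ in $\CP^1\times\CP^2\times\CP^3$. The three hyperplane classes restrict to $\ell:=h-e'$, $h-e$ and $h$. Hence
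\[
c_1(M)=4h-2e-e'=\ell+2(h-e)+h
\]
is a K\"ahler class, and Yau's theorem \cite{Yau} provides a metric of positive Ricci curvature.

The classes $h,\ell,e$ form a basis of $H^2(M;\Z)$. They satisfy $\ell^2=he=\ell e=0$, and each of $h^3$, $h^2\ell$, $e^3$ evaluates to $1$ on $[M]$. In the coordinates $\xi=\alpha h+\beta\ell+\gamma e$, we get
\[
C=\alpha^2(\alpha+3\beta)+\gamma^3,\qquad\det\operatorname{Hess}C=-216\,\alpha^2\gamma.
\]
Let $\theta\in\mathrm{GL}_3(\Z)$ satisfy $C\circ\theta=\pm C$. Replacing $\theta$ by $-\theta$ if needed, we may assume that $C\circ\theta=C$. Since $(\det\theta)^2=1$, the polynomial $\alpha^2\gamma$ is preserved as well. Unique factorization in $\Z[\alpha,\beta,\gamma]$ gives $\alpha\circ\theta=\pm\alpha$ and $\gamma\circ\theta=\gamma$. Therefore $\theta$ preserves $C-\gamma^3$, and so it preserves $\alpha+3\beta$. Reducing modulo $3$, we find $\alpha\circ\theta=\alpha$. It follows that $\beta\circ\theta=\beta$, so $\theta=\mathrm{id}$.
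\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thmA}}

We compute the degree at one regular point of $Z$, and then use the fact that $f_n$ is a self-map of $X$.

\begin{proof}[Proof of Theorem \ref{thmA}]
\proofpart{I}{The degree is $\pm1$}
Let $D\subset\R^N$ be the closed unit ball. Fix $\eta\in(0,1/10)$ so small that every map $g\colon D\to\R^N$ with $\Dis(g)\leq3\eta$ and $|g(0)|\leq3\eta$ lies at uniform distance less than $1$ from an orthogonal map. Such an $\eta$ exists by the Arzel\`a--Ascoli argument. If $g$ is also continuous, then the straight-line homotopy to the orthogonal map does not vanish on $\partial D$. So $g$ has Brouwer degree $\pm1$ at $0$.

Let $\delta=\delta(\eta,N)$ be given by Theorem \ref{th:reif}. By Theorem \ref{th:nc}, we may replace all the measures by $\mathcal H^N$, and we may choose $z\in Z$ with tangent cone $\R^N$. Pick $z_n\in Z_n$ with $\mathrm d(f_n(z_n),z)\leq\epsilon_n$. Multiply all distances by one large constant, so that all the spaces are $\RCD(-\delta,N)$ and $B_{1/\delta}(z)$ is $\delta/2$-close to a Euclidean ball. We keep the notation $\epsilon_n$ for the rescaled errors. The pointed length spaces $(Z_n,z_n)$ converge to $(Z,z)$, so $B_{1/\delta}(z_n)$ is $\delta$-close to a Euclidean ball for large $n$. We obtain charts
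\[
u\colon B_4(z)\to\R^N,\qquad u_n\colon B_4(z_n)\to\R^N,
\]
whose images contain $D$ by Remark \ref{rem:chart}.

Take $n$ so large that $2\epsilon_n\leq\eta$. The set $u_n^{-1}(D)$ lies within distance $1+\eta$ of $z_n$, so $f_n$ sends it into $B_2(z)$. Thus
\[
g_n:=u\circ f_n\circ u_n^{-1}\colon D\to\R^N
\]
is defined and continuous, with $\Dis(g_n)\leq3\eta$ and $|g_n(0)|\leq2\eta$. It therefore has degree $\pm1$ at $0$. Every point of $f_n^{-1}(z)$ lies within $2\epsilon_n$ of $z_n$, and hence in $u_n^{-1}(\operatorname{int}D)$. The degree of $f_n$ can be computed on any open set containing $f_n^{-1}(z)$, so $\deg f_n=\pm1$.

\proofpart{II}{Cohomology and homotopy type}
Let $f\colon X\to X$ have degree $\pm1$. By Poincar\'e duality, $f^*$ has a left inverse on $H^*(X;\Z)$. This left inverse is a surjective endomorphism of a finitely generated abelian group, so it is bijective. Hence $f^*$ is bijective.

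Now let $K\geq0$. The remaining argument is classical (cf.\ \cite{Hausmann}). The group $\pi:=\pi_1(X)$ is finite-by-crystallographic \cite[Proposition 2.5]{MN}, and hence virtually polycyclic. So $\pi$ is Hopfian and the ring $\Z\pi$ is Noetherian. A map of degree $\pm1$ is surjective on $\pi_1$, so $f$ is bijective on $\pi_1$. By \cite[Lemma 2.2]{Wall}, a lift $\tilde f$ is then surjective on each $H_i(\tilde X;\Z)$. This group is a finitely generated $\Z\pi$-module, and the kernels of the iterates of $\tilde f_*$ form an increasing chain of submodules. The chain stabilizes, which forces the surjection $\tilde f_*$ to be injective. By Whitehead's theorem, $f$ is a homotopy equivalence.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

\begin{proof}[Proof of Theorem \ref{thmB}]
\proofpart{I}{Local construction}
Fix a structure $Z$ on $X$. Its isometry group is compact, and isometries close to the identity act trivially on cohomology by Lemma \ref{lem:approx}(i). So the group acts on $H^j(X;\R)$ through a finite quotient, and we can choose an invariant inner product $b_Z$.

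By Theorem \ref{thmA} and Lemma \ref{lem:approx}(i) and (iii), there is $\epsilon>0$ such that, for every $\RCD(K,N)$-structure $Z'$ on $X$:
\begin{itemize}
\item[(a)] every continuous $\epsilon$-approximation $f\colon Z'\to Z$ satisfies $f^*\in\Lambda(X)$;
\item[(b)] if $f$ and $f'$ are two such maps, then $f'$ is homotopic to $g\circ f$ for some isometry $g$ of $Z$.
\end{itemize}
By Lemma \ref{lem:approx}(ii), $[Z]$ has an open neighbourhood $U_Z\subset\M_{K,N}(X)$ such that every $Z'$ with $[Z']\in U_Z$ admits a continuous $\epsilon/3$-approximation $f\colon Z'\to Z$. We set
\[
b_Z(Z'):=f^*\cdot b_Z\in\mathcal Q^j(X).
\]
By (b) and the invariance of $b_Z$, any continuous $\epsilon$-approximation gives the same value. In particular, $Z'\mapsto b_Z(Z')$ satisfies (i) over $U_Z$.

Suppose that $[Z_n']\to[Z']$ in $U_Z$, and let $h_n\colon Z_n'\to Z'$ be continuous $\epsilon_n$-approximations with $\epsilon_n\to0$. Then $f\circ h_n$ is a continuous $\epsilon$-approximation for large $n$, so
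\begin{equation}\label{eq:local}
b_Z(Z_n')=h_n^*\cdot b_Z(Z')\qquad\text{for large }n.
\end{equation}

\proofpart{II}{Gluing}
The space $\M_{K,N}(X)$ is metrizable. So it has a locally finite partition of unity $\{\chi_\nu\}$ such that the support of each $\chi_\nu$ lies in some $U_{Z_\nu}$. Define
\[
q_Z:=\sum_\nu\chi_\nu([Z])\,b_{Z_\nu}(Z).
\]
This is an inner product by convexity, and it satisfies (i). Near $[Z]$, only the finitely many $\nu$ with $[Z]\in\operatorname{supp}\chi_\nu$ contribute to the sum. Thus (ii) follows from \eqref{eq:local} and the continuity of the $\chi_\nu$.

Finally, if $[Z_n]\to[Z]$, then maps $f_n$ as in (ii) exist by Lemma \ref{lem:approx}(ii), and $f_n^*\in\Lambda(X)$ for large $n$. Hence $[q_{Z_n}]\to[q_Z]$, and $\mathcal J^j$ is continuous.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

Throughout this section:
\begin{itemize}
\item $B:=M\times F\times\Sph^3$, so that $X=B\times\Sph^5$;
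\item $g_B$ is a product metric of positive Ricci curvature on $B$, round on $\Sph^3$ (Proposition \ref{prop:fano});
\item $x\in H^5(X;\Z)$ and $y\in H^3(X;\Z)$ are the pull-backs of generators for $\Sph^5$ and $\Sph^3$;
\item $\xi_1,\xi_2,\xi_3$ is a basis of $H^2(M;\Z)$.
\end{itemize}
Since $F$ is $5$-connected, the K\"unneth formula gives
\[
H^2(X;\Z)=H^2(M;\Z),\qquad H^3(X;\Z)=\Z y,\qquad H^5(X;\Z)=W_\Z\oplus\Z x,
\]
where $W_\Z:=H^2(M;\Z)\,y=H^5(B;\Z)$. We put $W:=W_\Z\otimes\R$, and we identify $(W/W_\Z)/\{\pm1\}$ with $\Orb$ by means of the basis $\xi_iy$.

We first construct $\Phi$. For $q\in\mathcal Q^5(X)$, let $w(q)$ be the unique element of $W$ such that $x+w(q)$ is $q$-orthogonal to $W$. It depends continuously on $q$.

\begin{Lemma}\label{lem:w}
For every $\theta\in\Lambda(X)$, there are $\varepsilon,\varepsilon'\in\{\pm1\}$ and $w_0\in W_\Z$ such that $\theta|_W=\varepsilon\,\mathrm{id}$ and $\theta x=\varepsilon'x+w_0$. Moreover,
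\begin{equation}\label{eq:w}
w(\theta\cdot q)=\varepsilon'\big(\varepsilon\,w(q)+w_0\big)\qquad\text{for every }q\in\mathcal Q^5(X).
\end{equation}
\end{Lemma}

\begin{proof}
Triple products of classes of degree $2$ span the infinite cyclic subgroup $H^6(M;\Z)$ of $H^6(X;\Z)$. So $\theta$ preserves the cubic form $C$ up to sign, and it acts on $H^2$ by $\pm\mathrm{id}$ (Proposition \ref{prop:fano}). Also $\theta y=\pm y$. Hence $\theta$ acts on $W_\Z$ by a sign, and it acts on $H^5(X;\Z)/W_\Z\cong\Z$ by a sign as well.

The class $\theta(x+w(q))=\varepsilon'x+w_0+\varepsilon w(q)$ is orthogonal to $\theta W=W$ for the inner product $\theta\cdot q$. Multiplying it by $\varepsilon'$ gives \eqref{eq:w}.
\end{proof}

By Lemma \ref{lem:w}, $w$ induces a continuous map $\mathcal Q^5(X)/\Lambda(X)\to\Orb$. We compose it with the map $\mathcal J^5$ of Theorem \ref{thmB} and obtain
\[
\Phi\colon\M_{K,N}(X)\to\Orb,\qquad\Phi([Z])=[w(q_Z)].
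\]

To construct $\Sigma$, we let $G=\Z^3\rtimes\{\pm1\}$ act on $X$. We regard $X\to B$ as the sphere bundle associated with the trivial principal bundle $B\times\SO(6)$. Let $e_1,e_2,e_3$ be the standard basis of $\Z^3$.

\begin{Proposition}\label{prop:action}
The group $G$ acts on $B\times\SO(6)$ by smooth principal bundle automorphisms covering isometries of $g_B$, with the following property. If $\tau_i$ and $\sigma$ are the diffeomorphisms of $X$ induced by $e_i$ and $-1$, then
\[
\tau_i^*|_W=\mathrm{id},\quad\tau_i^*x=x+2c_i\,\xi_iy,\qquad\sigma^*|_W=-\mathrm{id},\quad\sigma^*x=x,
\]
for some non-zero integers $c_1,c_2,c_3$.
\end{Proposition}

\begin{proof}
Let $\sigma$ be the reflection of $\Sph^3$ in its equator, acting trivially on all the other factors. Then $\sigma^*y=-y$, and the formulas for $\sigma^*$ follow.

Choose disjoint closed discs $D_1,D_2,D_3$ in the open northern hemisphere of $\Sph^3$. The class $\xi_iy$ is pulled back from the finite complex $P_i:=(M\times D_i)/(M\times\partial D_i)$. By a theorem of Serre \cite[Chapter V]{Serre}, every integral class of odd degree $m$ on a finite complex has a non-zero multiple that is the pull-back of the generator under a map to $\Sph^m$. We apply this on $P_i$, and obtain a map $P_i\to\Sph^5$ sending the base point to a fixed $v_0\in\Sph^5$.

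Let $R_v$ denote the reflection of $\R^6$ in $v^\perp$. The map $\Sph^5\to\SO(6)$, $v\mapsto R_vR_{v_0}$, sends $v_0$ to the identity. Its composition with evaluation at $v_0$ has degree $\pm2$, because it factors through a map $\mathbb{RP}^5\to\Sph^5$ of degree $\pm1$. Composing these maps and smoothing, we get smooth maps $\psi_i\colon B\to\SO(6)$ such that:
\begin{itemize}
\item $\psi_i$ equals the identity outside $M\times F\times D_i$;
\item the map $b\mapsto\psi_i(b)v_0$ pulls the generator of $H^5(\Sph^5;\Z)$ back to $c_i\,\xi_iy$, with $c_i\neq0$.
\end{itemize}
The gauge transformation $\Psi_i(b,v):=(b,\psi_i(b)v)$ covers the identity of $B$, so it acts trivially on $W$. Restricting to a fibre and to $B\times\{v_0\}$ shows that $\Psi_i^*x=x+c_i\,\xi_iy$.

Now set
\[
\tau_i:=\Psi_i\circ\sigma\circ\Psi_i^{-1}\circ\sigma.
\]
Then $\sigma\tau_i\sigma=\tau_i^{-1}$. The map $\tau_i$ is a gauge transformation supported over $M\times F\times(D_i\cup\sigma D_i)$. These three sets are disjoint, so the $\tau_i$ commute, and we have defined an action of $G$. Applying $\Psi_i^*$, $\sigma^*$, $(\Psi_i^{-1})^*$ and $\sigma^*$ in turn gives
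\[
x\ \mapsto\ x+c_i\xi_iy\ \mapsto\ x-c_i\xi_iy\ \mapsto\ x-2c_i\xi_iy\ \mapsto\ x+2c_i\xi_iy.\qedhere
\]
\end{proof}

\begin{Proposition}\label{prop:family}
There is a smooth family $(g_t)_{t\in\R^3}$ of metrics of positive Ricci curvature on $X$ such that $\gamma\colon(X,g_t)\to(X,g_{\gamma t})$ is an isometry for all $\gamma\in G$ and $t\in\R^3$.
\end{Proposition}

\begin{proof}
The action of $G$ on $\R^3$ is proper and cocompact. So there is a non-negative $\chi\in C_c^\infty(\R^3)$ with $\sum_{\gamma\in G}\chi(\gamma^{-1}t)=1$ for all $t$. Fix a connection $A$ on $B\times\SO(6)$. Connections form an affine space, so we may define
\[
A_t:=\sum_{\gamma\in G}\chi(\gamma^{-1}t)\,\gamma_*A.
\]
The sum is locally finite in $t$, and $A_{\gamma t}=\gamma_*A_t$.

For $s>0$, let $g_{t,s}$ be the metric on $X$ for which $X\to(B,g_B)$ is a Riemannian submersion, with horizontal distribution given by $A_t$ and with round fibres of radius $s$. Since $G$ acts on $B$ by isometries, we have $g_{\gamma t,s}=\gamma_*g_{t,s}$. The fibres are totally geodesic, and $s\mapsto g_{t,s}$ is the canonical variation \cite[9.59 and 9.70]{Besse}. For a vertical unit vector $U$ and a horizontal unit vector $E$ of $g_{t,s}$, we therefore have, as $s\to0$,
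\[
\Ric(U,U)\geq\frac4{s^2},\qquad\Ric(E,E)=\Ric_{g_B}(E,E)+O(s^2),\qquad\Ric(E,U)=O(s).
\]
The implied constants are controlled by the curvature of $A_t$ and its first covariant derivative, so they are uniform for $t\in[0,1]^3$. Hence there is a single $s>0$ for which $g_{t,s}$ has positive Ricci curvature for all $t\in[0,1]^3$. By equivariance, the same holds for all $t\in\R^3$. We take $g_t:=g_{t,s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Proposition \ref{prop:family}, $t\mapsto[g_t]$ descends to a continuous map
\[
\Sigma\colon\Orb=\R^3/G\to\mathcal M_{\Ric>0}(X).
\]
Let $q_t\in\mathcal Q^5(X)$ be the inner product that Theorem \ref{thmB} assigns to the structure defined by $g_t$. Applying Theorem \ref{thmB}(ii) to the identity maps of $X$, we see that $t\mapsto q_t$ is continuous. By Theorem \ref{thmB}(i), $q_t=\gamma^*\cdot q_{\gamma t}$ for all $\gamma\in G$.

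The composition $\Orb\to\Orb$ in the statement is induced by the continuous map $\omega\colon\R^3\to W$, $\omega(t):=w(q_t)$. Equation \eqref{eq:w} and Proposition \ref{prop:action} give
\begin{equation}\label{eq:omega}
\omega(t+e_i)=\omega(t)-2c_i\,\xi_iy,\qquad\omega(-t)=-\omega(t).
\end{equation}
The linear map $\lambda\colon\R^3\to W$ with $\lambda(e_i)=-2c_i\,\xi_iy$ also satisfies \eqref{eq:omega}, and so does $(1-r)\omega+r\lambda$ for each $r\in[0,1]$. These maps descend to a homotopy of maps $\Orb\to\Orb$. Our composition is therefore homotopic to the map induced by the matrix $\operatorname{diag}(-2c_1,-2c_2,-2c_3)$, which is a rational homotopy equivalence by Lemma \ref{lem:orb}.

It follows that $\pi_d(\Orb)\otimes\Q$ injects into the rational homotopy group of every space through which the composition factors. Lemma \ref{lem:orb} now gives \eqref{eq:rank}, and also Corollary \ref{corA}.
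\end{proof}

\subsection{Proof of Theorem \ref{thmD}}

For a closed flat manifold $Y=\R^k/\Gamma$, let $\mathscr M_{\mathrm{flat}}(Y)$ be the space of flat metrics on $Y$ up to isometry, with the Gromov--Hausdorff topology. We use two known facts.

First, if $k\geq2$ and $X$ is as in Theorem \ref{thmD}, then $\M_{0,N+k}(X\times Y)$ retracts onto $\mathscr M_{\mathrm{flat}}(Y)$ \cite[Proposition 3.7]{MN}.

Second, $\mathscr M_{\mathrm{flat}}(Y)$ is homeomorphic to $\mathcal T/\mathcal N$ \cite{Wolf}, \cite[Section 4]{BDP}. Here $\mathcal T$ is the cone of inner products on $\R^k$ invariant under the holonomy group, and $\mathcal N$ is the group of linear parts of the affine maps normalizing $\Gamma$. (A sequence converging in $\mathscr M_{\mathrm{flat}}(Y)$ does not collapse, so by the Cheeger--Gromov theorem it converges smoothly up to diffeomorphisms. The choice of topology therefore does not matter.)

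\begin{Proposition}\label{prop:flat}
There is a closed flat $18$-manifold $Y$ such that $\mathscr M_{\mathrm{flat}}(Y)$ is homotopy equivalent to $\Sym^2(\mathbb T^3)$.
\end{Proposition}

\begin{proof}
\proofpart{I}{The manifold}
Let $\Pi=\langle a,b\mid bab^{-1}=a^{-1}\rangle$ be the Klein bottle group, acting on $\R^2$ by $a(s,t)=(s+1,t)$ and $b(s,t)=(-s,t+1)$. Let $\zeta$ be a primitive $15$th root of unity, and let $L=L_+\oplus L_-$, where $L_\pm=\Z[\zeta]\cong\Z^8$. We let $a$ act on $L$ by $-1$, and we let $b$ act on $L_\pm$ by multiplication by $\pm\zeta$.

The group $\Gamma:=L\rtimes\Pi$ is torsion-free. It acts properly and cocompactly on $V:=(L\otimes\R)\oplus\R^2$ by affine maps, and the linear parts form a finite group. So $Y:=V/\Gamma$ is a closed flat manifold of dimension $18$.

Choose four pairwise non-conjugate complex embeddings $\iota_1,\dots,\iota_4$ of $\Q(\zeta)$. They identify $L_\pm\otimes\R$ with $\mathbb C^4$. The holonomy representation $V$ is then the sum of eight irreducible planes and two lines. These ten summands are pairwise non-isomorphic, since $b$ has different eigenvalues on them. An invariant inner product thus amounts to one scale factor on each summand. Taking logarithms, we get $\mathcal T=\R^4\times\R^4\times\R^2$.

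\proofpart{II}{The normalizer}
By Bieberbach's theorem, every automorphism of $\Gamma$ is induced by an affine map. The automorphisms below therefore all contribute to $\mathcal N$.
\begin{itemize}
\item Multiply $L_+$ and $L_-$ by two units of $\Z[\zeta]$, and fix $\Pi$. This translates $\R^4\times\R^4$ by an arbitrary element of $U\times U$, where $U\subset\R^4$ is the image of the units under $u\mapsto(\log|\iota_i(u)|)_i$. By Dirichlet's unit theorem, $U$ is a discrete subgroup of rank $3$.
\item Exchange $L_+$ and $L_-$, fix $a$, and send $b$ to $ab$. This exchanges the two copies of $\R^4$.
\end{itemize}

We claim that these generate the action of $\mathcal N$ on $\mathcal T$. An element $T\in\mathcal N$ normalizes the holonomy group, so it permutes the irreducible summands. It preserves each of the two lines, since exactly one of them is a trivial representation. It also preserves the translation lattice of $\Gamma$, which meets both lines. So $T$ acts by a sign on each line, and it acts trivially on the factor $\R^2$ of $\mathcal T$. Likewise, $T$ preserves $L\otimes\R$, and hence $L$.

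The corresponding automorphism of $\Gamma/L=\Pi$ sends $b$ to some $a^ib^{\pm1}$, because $\langle a\rangle$ is characteristic in $\Pi$ with quotient $\Z$. Composing with the exchange if necessary, we may assume that $i$ is even. Then $TbT^{-1}=b^{\pm1}$ on $L$. The eigenvalues of $b$ have order $15$ on $L_+$ and order $30$ on $L_-$, so $T$ preserves $L_+$ and $L_-$. On each of them it is linear or conjugate-linear over $\Z[\zeta]$. It is therefore multiplication by a unit, possibly composed with complex conjugation. Conjugation acts trivially on $\mathcal T$, and the claim follows.

We conclude that $\mathcal T/\mathcal N=\Sym^2(\R^4/U)\times\R^2$, where $\R^4/U\cong\mathbb T^3\times\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
The first assertion follows from Proposition \ref{prop:flat} and the retraction recalled above. The sum map $\Sym^2(\mathbb T^3)\to\mathbb T^3$ is a fibre bundle: a local trivialization is obtained by translating both points by half of a small vector. Its fibre over $0$ consists of the pairs $\{t,-t\}$, so it is $\Orb$. Since $\Orb$ is simply connected, the homotopy exact sequence gives $\pi_1(\Sym^2(\mathbb T^3))=\Z^3$, and $\pi_d(\Sym^2(\mathbb T^3))=\pi_d(\Orb)$ for $d\geq2$. Lemma \ref{lem:orb} completes the proof.
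\end{proof}

\subsection{Proof of Theorem \ref{thmE}}

Let $X=\Sph^2\times H\times\mathbb T^{N-5}$. Then $\pi_1(X)=\Delta\times\Z^{N-5}$, where
\begin{equation}\label{eq:HW}
\Delta:=\pi_1(H)=\langle a,b\mid ab^2a^{-1}=b^{-2},\ ba^2b^{-1}=a^{-2}\rangle.
\end{equation}
The subgroup $\Delta$ is the kernel of $\pi_1(X)\to H_1(X;\Q)$, so it is characteristic.

Given an $\RCD(0,N)$-structure $Z$ on $X$, its universal cover splits as $S\times\R^{N-2}$. The soul $S$ is a compact $\RCD(0,2)$ space homotopy equivalent to $\Sph^2$. By the classification in \cite{Navarro}, it is homeomorphic to $\Sph^2$. Let $\rho\colon\pi_1(X)\to\Iso(S)$ be the action on the soul, and set
\[
\mathcal P:=\{[Z]\in\M_{0,N}(X):\rho(\Delta)\text{ is trivial}\}.
\]
This is well defined, because an isomorphism of structures lifts to a product map between the universal covers \cite[proof of Lemma 2.1]{MN}. For an isometry $g$ of a soul, we write $|g|:=\sup_s\mathrm d(gs,s)$.

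\begin{Lemma}\label{lem:soul}
Let $Z_n\to Z$ in $\M_{0,N}(X)$, with souls $S_n$ and $S$, and actions $\rho_n$ and $\rho$.
\begin{itemize}
\item[(i)] There are automorphisms $\psi_n$ of $\pi_1(X)$ such that $|\rho_n(\psi_n\gamma)|\to|\rho(\gamma)|$ for every $\gamma\in\pi_1(X)$.
\item[(ii)] There is $c>0$ such that, for large $n$, every non-trivial $g\in\Iso(S_n)$ with $g^4=\mathrm{id}$ satisfies $|g|\geq c$.
\end{itemize}
\end{Lemma}

\begin{proof}
By \cite[Theorem A]{MN}, there are automorphisms $\psi_n$ and pointed approximations $\tilde f_n\colon S_n\times\R^{N-2}\to S\times\R^{N-2}$ with $\tilde f_n\circ\psi_n(\gamma)=\gamma\circ\tilde f_n$. For fixed $\gamma$, the element $\psi_n(\gamma)$ moves the base point by a bounded amount. By \cite[Lemma 3.3 and Proposition 3.5]{MN}, there are $\epsilon_n$-approximations $k_n\colon S_n\to S$, with $\epsilon_n\to0$, such that the $S$-component of $\tilde f_n(s,v)$ is $o(1)$-close to $k_n(s)$, uniformly for $s\in S_n$ and bounded $v$. Taking $S$-components in the equivariance relation at the points $(s,0)$ gives
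\[
\sup_{s\in S_n}\mathrm d\big(k_n(\rho_n(\psi_n\gamma)s),\ \rho(\gamma)k_n(s)\big)\to0.
\]
This proves (i).

Suppose that (ii) fails. Replacing $g$ by $g^2$ when necessary, we find along a subsequence non-trivial involutions $g_n\in\Iso(S_n)$ with $|g_n|\to0$. By Lemma \ref{lem:approx} and Theorem \ref{thmA}, applied to $\Sph^2$, there are continuous approximations $f_n\colon S_n\to S$ of degree $\pm1$, with errors tending to $0$. The uniform distance between $f_n$ and $f_n\circ g_n$ tends to $0$. Identify $S$ topologically with the unit sphere of $\R^3$. For large $n$, the map $f_n$ is then homotopic to the $g_n$-invariant map
\[
\frac{f_n+f_n\circ g_n}{\|f_n+f_n\circ g_n\|}.
\]
By Ker\'ekj\'art\'o's theorem \cite{Kolev}, every compact group of homeomorphisms of $\Sph^2$ is conjugate to a subgroup of $\mathrm O(3)$. So the quotient of $S_n$ by $g_n$ is a disc, a projective plane, or a sphere onto which $S_n$ maps with degree $\pm2$. In each case, an invariant map has even degree. This is a contradiction.
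\end{proof}

\begin{proof}[Proof of Theorem \ref{thmE}]
We show that $\mathcal P$ is closed, open, non-empty and proper. Consider a sequence $Z_n\to Z$ as in Lemma \ref{lem:soul}, and recall that $\psi_n(\Delta)=\Delta$. If every $[Z_n]$ lies in $\mathcal P$, then $|\rho(\gamma)|=0$ for all $\gamma\in\Delta$, by Lemma \ref{lem:soul}(i). So $\mathcal P$ is closed.

Suppose instead that $[Z]\in\mathcal P$, and put $a_n:=\rho_n(\psi_na)$ and $b_n:=\rho_n(\psi_nb)$. These isometries generate $\rho_n(\Delta)$ and satisfy the relations \eqref{eq:HW}. Moreover, $|a_n|\to0$ and $|b_n|\to0$. By Ker\'ekj\'art\'o's theorem, we may regard them as elements of $\mathrm O(3)$.

If $b_n^4\neq\mathrm{id}$, then $b_n^2$ is a rotation through an angle other than $0$ or $\pi$. One of $\pm a_n$ is a rotation, and it conjugates $b_n^2$ to its inverse. It therefore reverses the axis of $b_n^2$, so it is a half-turn, and $a_n^2=\mathrm{id}$. In all cases, one of $a_n$, $b_n$ has order dividing $4$. For large $n$, this element is trivial by Lemma \ref{lem:soul}(ii). The relations \eqref{eq:HW} then show that the other element has order dividing $4$, so it is trivial too. Hence $[Z_n]\in\mathcal P$ for large $n$, and $\mathcal P$ is open.

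The product of a round metric and flat metrics lies in $\mathcal P$. For a structure outside $\mathcal P$, define $\Delta\to\mathrm{SU}(2)$ by sending both $a$ and $b$ to $\operatorname{diag}(i,-i)$. This respects \eqref{eq:HW}. The associated principal $\mathrm{SU}(2)$-bundle over the $3$-manifold $H$ is trivial, because $\mathrm{SU}(2)$ is $2$-connected. Let $\Delta$ act on the round $\Sph^2$ through $\mathrm{SU}(2)\to\SO(3)$. Then $(\Sph^2\times\R^3)/\Delta$ is diffeomorphic to $\Sph^2\times H$, and it carries a locally product metric of non-negative curvature. Its product with a flat $\mathbb T^{N-5}$ is an $\RCD(0,N)$-structure on $X$ for which $\rho(\Delta)$ has order $2$.
\end{proof}

\end{document}
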